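\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\HH}[1]{\mathcal{H}^{#1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\MI}{\mathbf{I}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[The dimension gap for Furstenberg sets]{Narrowing the dimension gap for Furstenberg sets at the sharp exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Furstenberg sets, Hausdorff measure, dimension function, sumsets.}
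\subjclass{Primary 28A78, 28A80}

\begin{abstract}
A planar set is an $F^+_\alpha$-set if, in every direction, it meets some line in a set of positive $\alpha$-dimensional measure. By the theorem of Ren and Wang such a set has Hausdorff dimension at least $\frac{1+3\alpha}2$, and this exponent is sharp. We prove that for $0<\alpha<1$ it has positive Hausdorff measure for the dimension function
$x^{\frac{1+3\alpha}2}\exp\exp\big(25(\log\log\frac1x)^{2/3}\big)$.
The second factor is eventually smaller than $\exp(\log^\e\frac1x)$ for every $\e>0$. We also prove the discretized Furstenberg estimate with the same loss.

The proof is self-contained. It relates the incidences between points and lines to a sumset of two sets of scales. The main difficulty is that each run of this sumset carries an error, and there may be too many runs to add these errors up.
\end{abstract}
\maketitle

\section{Introduction}

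This paper concerns the size of planar Furstenberg sets on a scale finer than Hausdorff dimension. We show that the sharp dimension bound persists for a Hausdorff measure whose dimension function exceeds the critical power by a very slowly growing factor.

Let $0<\alpha\le1$. A set $E\subseteq\R^2$ is an \emph{$F_\alpha$-set} if in each direction there is a line $\ell$ with $\dim(E\cap\ell)\ge\alpha$. Wolff \cite{Wol} proved that $\dim E\ge\max\{2\alpha,\alpha+\frac12\}$, and gave examples of dimension $\frac{1+3\alpha}2$. The first improvement of the lower bound came from the work of Katz--Tao \cite{KT} and Bourgain \cite{Bou}. Building on Orponen and Shmerkin \cite{OS}, Ren and Wang \cite{RW} proved that Wolff's examples have the smallest possible dimension.

To ask for more than the dimension, one needs a hypothesis on measure.

\begin{definition}
A \emph{dimension function} is a non-decreasing, right continuous function $h$, defined near $0$, with $h(0)=0$. The associated Hausdorff measure is denoted by $\HH h$. A set $E\subseteq\R^2$ is an \emph{$F^+_\alpha$-set} if in each direction there is a line $\ell$ with $\HH\alpha(E\cap\ell)>0$.
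\end{definition}

Molter and Rela \cite{MR1} posed the problem of finding the exact dimension function of such classes. They measured the answer by the \emph{gap} between an admissible function and the critical power, and showed that in both of Wolff's lower bounds the gap can be taken to be a power of $\log\frac1x$. In \cite{MR2} they constructed $F_\alpha$-sets that are null for $x^{(1+3\alpha)/2}\log^{-\theta}\frac1x$ when $\theta>\frac{1+3\alpha}2$. For Kakeya sets the gap was found by Keich \cite{Kei}, up to powers of $\log\log\frac1x$. At the sharp exponent and for $\alpha<1$, the theorem of \cite{RW} allows the gap $x^{-\e}$ for every $\e>0$, and gives no explicit rate.

For small $x>0$ put
\[
\Phi(x)=\exp\exp\big(25(\log\log\tfrac1x)^{2/3}\big).
\]
Note that $\log\Phi(x)=o(\log^\e\frac1x)$ for every $\e>0$.

\begin{theorem}\label{thm:main}
Let $0<\alpha<1$ and $h(x)=x^{\frac{1+3\alpha}2}\Phi(x)$. Then $\HH h(E)>0$ for every $F^+_\alpha$-set $E$.
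\end{theorem}

This follows from an estimate at a single scale, in which the family of lines may have any dimension $\beta$ in the range where the sharp exponent is $\frac{3\alpha+\beta}2$.

\begin{theorem}\label{thm:disc}
Let $0<\alpha<\beta\le2-\alpha$, let $\delta$ be small in terms of $\alpha$ and $\beta$, and let $A\le\exp\exp\big((\log\log\frac1\delta)^{2/3}\big)$. Let $\mathcal L$ be a finite non-empty set of lines $y=zx+w$ with $0\le z\le1$, and let $E\subseteq[0,1]\times\R$. Assume that for all $r\ge\delta$:
\begin{itemize}
\item each ball of radius $r$ in the $(z,w)$-plane contains at most $Ar^\beta\#\mathcal L$ of the lines;
\item for each $\ell\in\mathcal L$, a probability measure $\nu_\ell$ on $E\cap\ell$ gives mass at most $Ar^\alpha$ to each ball of radius $r$.
\end{itemize}
Then at least $\delta^{-\frac{3\alpha+\beta}2}/\Phi(\delta)$ squares of side $\delta$ are needed to cover $E$.
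\end{theorem}

We do not reach a power of $\log\frac1x$. Whether such a gap suffices in Theorem \ref{thm:main} remains open.

Here is the idea of the proof. Choose a random line, and a random point on it. Consider the set of scales at which the point is free to slide along the line, and the set of scales at which the line is free to turn about the point. Sliding, turning, sliding back and turning back produces a vertical translation, whose size is the product of the two displacements. So the height of the point should be equidistributed at every scale in the \emph{sumset} of these two sets, and this sumset is large by the theorems of Besicovitch \cite{Bes} and Mann \cite{Man}. The scales split naturally into blocks. For a long block we can afford an error, and we use Fourier analysis. For short blocks we prove an estimate with no error per block. Its total error is proportional to a certain mutual information, and a suitable choice of the starting scale turns that same information into a gain.

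The proof does not use \cite{Bou,OS,RW}, but it owes several ideas to earlier work. The high--low method comes from Guth, Solomon and Wang \cite{GSW}, and our long blocks resemble the semi-well-spaced sets of \cite{RW}. Branching functions on the space of point--line pairs appear in Cohen, Pohoata and Zakharov \cite{CPZ}. Local product structure is central in \cite{OS}. The principle that approximate invariance forces full branching goes back to Bourgain \cite{Bou}, Hochman \cite{Hoc} and Shmerkin \cite{Shm}; it was recently applied to spread-out Furstenberg sets in \cite{OS2,CSWZ}. Rectangles at complementary scales also drive the argument of Dyatlov and Jin \cite{DJ}.

Section \ref{sec:not} fixes the notation and defines the blocks. Long blocks are treated in Section \ref{sec:long} and short blocks in Section \ref{sec:short}. In Section \ref{sec:sum} we combine them into a lower bound for the mutual information between a point and a line. Section \ref{sec:F} deduces the two theorems above.

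\section{Notation, conventions and further definitions}\label{sec:not}

Fix $s_0\in(0,\frac12)$. The integer $n$ is large in terms of $s_0$, and $q\sim(\log n)^3$ is a power of two. Implicit constants and exponents $C$ depend only on $s_0$. We write $A\lessapprox B$ for $A\le q^CB$. A quantity is \emph{negligible} if it is at most $n^Cq^{-q}$, and a property holds \emph{almost always} if it fails with negligible probability. For $r\in\R$ we put $r_i=q^{-i}\lfloor q^ir\rfloor$.

\begin{definition}
A \emph{flag} is a triple $(x,z,w)\in[0,1)^2\times\R$. It represents the line of slope $z$ and intercept $w$, marked at the point $(x,y)$, where $y=zx+w$. It is \emph{generic} if, for all $0\le j,l\le2n$, the numbers $x$, $z$, $y-z_jx$ and $w+zx_j$ are at distance at least $q^{-l-q}$ from $q^{-l}\Z$. A \emph{law} is a finitely supported probability measure on generic flags.
\end{definition}

Conditioning a law gives a law, and so does the duality $(x,y,z,w)\mapsto(z,-w,x,-y)$. All statements below are uniform over laws.

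For $0\le i,j,l\le n$ with $l\le i+j$, the \emph{cell} of a flag is
\[
\mathsf C(i,j,l)=\big(x_i,\ z_j,\ (y-z_jx)_l\big).
\]
We call the three indices the \emph{row}, the \emph{column} and the \emph{level}. We have $y-z_jx=w+zx_i-z_jx_i+O(q^{-i-j})$. Hence a cell determines each coarser cell up to $O(1)$ choices, and two cells determine in the same way the cell indexed by the maximum of their triples. Genericity gives an exact version of this:
\begin{equation}\label{eq:det}
\begin{gathered}
x_i,\ z_j\text{ and an approximation of $w+zx_i$ within $O(q^{-l})$}\\
\text{determine }\mathsf C(i',j',l')\text{ if }i'\le i,\ j'\le j,\ l'\le\min(l,i+j')-2q.
\end{gathered}
\end{equation}

Write $\iota(U\mid V)=-\log_q\PP(U\mid V)$, evaluated at the values actually taken. By Markov's inequality, each of the following fails with probability at most $q^{-r}$:
\begin{itemize}
\item[(a)] $\iota(U\mid V,V')\le\iota(U\mid V)+r$;
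\item[(b)] $\iota(U\mid V)\le\log_qk+r$, if $U$ has at most $k$ values given $V$;
\item[(c)] $\iota(U)-H\le\iota'(U)\le\iota(U)+r$, where $\iota'$ and the probability refer to the law conditioned on an event of probability at least $q^{-H}$.
\end{itemize}
Define the random variables $F(i,j,l)=\iota(\mathsf C(i,j,l))$ and $G(a,b)=F(a,b,a+b)$, and
\[
K(a,a')=\iota(x_{a'}\mid x_a,z_n,w_n),\qquad M(b,b')=\iota(z_{b'}\mid z_b,x_n,y_n).
\]
Thus $K$ measures the freedom of the point on its line, and $M$ the freedom of the line through its point. The next lemma follows at once from (a) and (b).

\begin{lemma}\label{lem:sub}
Almost always the following hold, up to errors $O(q)$. The function $F$ is non-decreasing and $1$-Lipschitz in each variable. It is submodular: $F(\mathbf p)+F(\mathbf p')\ge F(\mathbf p\vee\mathbf p')+F(\mathbf p\wedge\mathbf p')$ whenever these are defined. The functions $K$ and $M$ are the increments of $F(\cdot,n,n)$ and $F(n,\cdot,n)$. Duality exchanges rows with columns.
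\end{lemma}

The mutual information between the point and the line, in the box with \emph{corner} $(a,b)$ and size $t$, is
\[
I(a,b;t)=F(a+t,b,l)+F(a,b+t,l)-F(a+t,b+t,l)-G(a,b),
\]
where $l=a+b+t$. Once a corner is fixed we use it as the origin: we subtract $(a,b,a+b)$ from all triples, and $G(a,b)$ from $F$. We then write $I(t)=I(0,0;t)$ and
\[
K_t(a)=F(a,t,t)-F(0,t,t),\qquad M_t(b)=F(t,b,t)-F(t,0,t),
\]
and we denote their increments by $K_t(a,a')$ and $M_t(b,b')$. Up to $O(q)$, these increments decrease with $t$ and dominate those of $K$ and $M$. Also, up to $O(q)$,
\begin{gather}
F(t,0,t)=I(t)+K_t(t),\qquad F(0,t,t)=I(t)+M_t(t),\label{eq:marg}\\
I(t)\ge G(a,t-a)-K_t(a)-M_t(t-a),\label{eq:valley}\\
G(a,c')-G(a,c)-M_t(c,c')\ge I(a,c;c'-c)\ge0\qquad(a+c'\le t).\label{eq:restart}
\end{gather}
The first line is an identity, and each inequality is one application of submodularity.

Now fix an integer $W\ge q^5$ and numbers $s,\lambda>0$ with $s_0/3\le s$ and $s+2\lambda\le1-s_0/3$. Put
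\[
\rho(t)=st+\lambda\min(t,W),\qquad X_1=q^4.
\]

\begin{definition}
The \emph{block} starting at the column $c$ is $[c,c']$, where $c'$ is the first column such that
\begin{equation}\label{eq:block}
M(c,c')\ge X_1\qquad\text{and}\qquad M(c,c')+\rho(c'-c)\le c'-c-X_1.
\end{equation}
If the available columns run out first, the block is \emph{unfinished}. A block is \emph{thin} if the first inequality fails before its right endpoint, and \emph{dense} otherwise. It is \emph{short} if its length is at most $W$, and \emph{long} otherwise.
\end{definition}

By Lemma \ref{lem:sub}, a thin block has $M(c,c')\le2X_1$. A dense block satisfies
\begin{equation}\label{eq:dense}
M(c,c+t)\ge t-\rho(t)-3X_1\qquad(0\le t\le c'-c).
\end{equation}
Indeed, the second inequality in \eqref{eq:block} fails from the moment the first one holds until the block ends, and $t-\rho(t)$ is increasing.

\section{The bound for long blocks}\label{sec:long}

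In this section we estimate the information in a single block. The first lemma is a form of Kaufman's argument \cite{Kau}: two transversal lines locate their common point.

\begin{lemma}\label{lem:kau}
Almost always, for every corner and all $d\le t$ with $M(0,d)\ge X_1$, there is $e\le d$ such that
\[
G(0,t)-G(0,e)-M_t(e,t)\ge K_t(t-e)-O(q).
\]
\end{lemma}

\begin{proof}
Fix the corner, $d$ and $t$. Let $\Omega$ be the set of flags that satisfy Lemma \ref{lem:sub} but violate the claim, and suppose that $\PP(\Omega)\ge q^{-q}$. Put $P=\mathsf C(t,0,t)$ and $L=\mathsf C(0,t,t)$.

Take two flags that are independent given $P$. Both lie in $\Omega$ with probability at least $q^{-2q}$. The probability that the first lies in $\Omega$ and that they share $z_d$ is at most $q^{-X_1+O(q)}$. So for some $e<d$, with probability at least $q^{-3q}$, both lie in $\Omega$ and they share $z_e$ but not $z_{e+1}$. This probability can only increase if we make the flags independent given $(P,z_e)$ instead.

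For this new coupling and $\xi=x_{t-e}$, outside probability $q^{-4q}$,
\begin{align*}
\iota(\xi\mid L)-\iota(\xi\mid L,L')&=\iota(L'\mid L)-\iota(L'\mid L,\xi)\\
&\le\iota(L'\mid\mathsf C(0,e,e))-\iota(L'\mid P,z_e)+O(q).
\end{align*}
By genericity, the slopes of our pairs differ by at least $q^{-e-q-1}$. Hence $L$ and $L'$ leave only $q^{O(q)}$ values for $\xi$, and $\iota(\xi\mid L,L')=O(q)$. So the right side of the claim for either flag is bounded by the left side for the other. The flag with the smaller value of $K_t(t-e)$ then satisfies the claim, a contradiction.
\end{proof}

The second lemma is a high--low inequality. Given a corner and a column $e$, put $e(t)=\min(t,e)$, $a(t)=t-e(t)$ and
\[
\Upsilon(t)=G(a(t),e(t))-K_t(a(t))-M_t(e(t)).
\]
Then $\Upsilon(t)=I(t)$ for $t\le e$, and $\Upsilon(t)\le I(t)+O(q)$ always.

\begin{lemma}\label{lem:hl}
Almost always the following holds for every corner, all $e\le T$, and all functions $\Pi_1,\Pi_2=O(n)$ that are affine on each of $O(1)$ intervals. If for all $t\le T$
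\[
F(t,0,t)\ge\Pi_1(t),\qquad G(a(t),e(t))-2K_t(a(t))\ge\Pi_2(t),
\]
then
\[
T-\Upsilon(T)\le\max_{t\le T}\Big(t+\tfrac12\big(e(t)-\Pi_1(t)-\Pi_2(t)\big)\Big)_++O(q).
\]
\end{lemma}

\begin{proof}
After rounding there are $n^{O(1)}$ choices of the parameters, so we may fix them. Condition on the cell of the corner, and rescale it affinely to unit size. Let $\Omega$ be a set of flags that satisfy the hypotheses and Lemma \ref{lem:sub}, with $\PP(\Omega)\ge q^{-2q}$, on which the three terms of $\Upsilon(T)$ are constant to within $1$. It suffices to prove the conclusion on $\Omega$. By (b), we may also assume that on $\Omega$ cells which determine each other up to $O(1)$ choices have the same probability, up to a factor $q^{O(q)}$.

In each cell $\mathsf C(T,0,T)$ that meets $\Omega$, choose the point $p=(x_p,y_p)$ of a flag in $\Omega$, and let $f(p)$ be the probability of the cell. In the same way define lines $\ell=(z_\ell,w_\ell)$ and weights $g(\ell)$ from the cells $\mathsf C(0,T,T)$. Write $\ell\sim_tp$ if some flag of $\Omega$ in the cell of $\ell$ has $x_{a(t)}=(x_p)_{a(t)}$. Let $\phi\ge0$ be a smooth bump that is at least $1$ on a large interval, let $\phi_t(r)=q^t\phi(q^tr)$, and set
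\[
\mathcal I_t=\sum_{\ell\sim_tp}f(p)g(\ell)\,\phi_t(y_p-z_\ell x_p-w_\ell).
\]
Call the cells $\mathsf C(a(t),e(t),t)$ the \emph{tubes} of level $t$.

The lines that come from a tube $\tau$ of level $T$ have total weight at least $\PP(\Omega\cap\tau)q^{K_T(a(T))-O(q)}$. Its points have total weight at least $\PP(\Omega\cap\tau)q^{M_T(e)-O(q)}$. At most $q^{G(a(T),e)+1}$ tubes meet $\Omega$. By the Cauchy--Schwarz inequality,
\[
\mathcal I_T\ge q^{T-\Upsilon(T)-O(q)}.
\]
Also $\mathcal I_0\lesssim1$. Since $\ell\sim_tp$ implies $\ell\sim_{t-1}p$, we have $\mathcal I_t\le\mathcal I_{t-1}+|\mathcal J_t|$, where $\mathcal J_t$ is defined like $\mathcal I_t$ but with the kernel $\psi=\phi_t-\phi_{t-1}$.

By Plancherel's theorem in $y$ and then in $x$, the kernel $\psi(y-zx-w)$ has norm $\sup_r|\hat\psi(r)||r|^{-1/2}\lessapprox q^{-t/2}$ on $L^2(\R^2)$. Work in one vertical strip of width $q^{-a(t)}$, and measure $x$ from its left side. In this strip the set of admitted lines is fixed. Group the points into squares $\omega$ of side $q^{-t}$, and the lines into rectangles $\tau$ of size $q^{-e(t)}\times q^{-t}$, which correspond to the tubes. Use the fundamental theorem of calculus in each of the four variables to replace values of the kernel by averages over $\omega\times\tau$. The rescaled derivatives that appear are kernels of the same kind, multiplied by bounded functions of $x$ and of $z$. Summing over the strips, we get
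\[
|\mathcal J_t|\lessapprox q^{t+e(t)/2}\Big(\sum_\omega f(\omega)^2\Big)^{1/2}\Big(\sum_\tau g(\tau)^2\Big)^{1/2}.
\]
The first sum is $\lesssim q^{-\Pi_1(t)}$. A line admitted in a tube $\tau$ has
\[
g(\ell)\le\PP(\ell,\tau)\,q^{K_t(a(t))+O(q)}\le\PP(\ell,\tau)\,\PP(\tau)^{-1/2}q^{-\Pi_2(t)/2+O(q)}.
\]
So the second sum is at most $q^{-\Pi_2(t)+O(q)}$, and the lemma follows.
\end{proof}

We can now estimate a dense block, provided that its initial part is under control. Put $W_1=100X_1/\lambda$, and assume that $W_1\le W$.

\begin{proposition}\label{prop:dense}
Almost always the following holds for every corner. Let $[0,d]$ be a dense block, and let $T\le d$ if it is unfinished. Suppose that
\[
K(0,t)\ge\rho(t)+\lambda\min(t,W)-X_1\qquad(t\le T),
\]
and that $I(t)\ge t-\cE_1$ for $t\le\min(d,T,W_1)$, where $\cE_1\ge X_1$. Then
\[
I(T)\ge\min\{T,\ M(0,d)+\rho(T)\}-O(\cE_1).
\]
\end{proposition}

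\begin{proof}
Let $\Delta_1$ be the maximum of $t-I(t)$ over $t\le\min(d,T)$. Apply Lemma \ref{lem:hl} at a level where it is attained, with $e$ equal to that level. Take the lower bounds given by \eqref{eq:marg}, \eqref{eq:dense} and the hypotheses. The levels $t\le W_1$ contribute at most $\cE_1+3X_1$, and the others at most $\Delta_1-40X_1$. Hence $\Delta_1=O(\cE_1)$, which settles the case $T\le d$.

Let $T>d$. Put $M=M(0,d)$ and $\Theta(t)=\min\{t,M+\rho(t)\}$. Then $t-\Theta(t)$ is non-decreasing, and it is $O(X_1)$ for $t\le d$. Let $e$ be the last column with $M(e,d)\ge X_1$, so that $M(0,e)\ge M-2X_1$. Suppose that on some range of levels we know
\[
I(t)\ge\Theta(t)-\Delta,\qquad \Upsilon(t)\ge e+K_t(t-e)-\Delta'\quad(t\ge e).
\]
Up to $O(\cE_1)$ we can then take $\Pi_1(t)=\Theta(t)+\rho(t)-\Delta$, and take $\Pi_2(t)$ to be $2t-\rho(t)$ for $t<e$ and $e+M-\Delta'$ for $t\ge e$. Lemma \ref{lem:hl} gives, for the levels $t\ge e$ of that range,
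\begin{equation}\label{eq:half}
\Theta(t)-\Upsilon(t)\le\tfrac12(\Delta+\Delta')+O(\cE_1),
\end{equation}
assuming as we may that $\Delta,\Delta'\ge0$.

First use the range $t\le d$. Here we can take $\Delta=O(\cE_1)$, and $\Delta'=\Delta_2+O(q)$ with $\Delta_2=\max_{e\le t\le d}(t-\Upsilon(t))_+$, because $K_t(t-e)\le t-e+O(q)$. So \eqref{eq:half} gives $\Delta_2=O(\cE_1)$.

Next let $t>d$. We have $\Upsilon(t)=G(0,e)-M_t(e)+I(0,e;t-e)$. Lemma \ref{lem:kau} at the corner $(0,e)$, together with \eqref{eq:restart}, gives $e'\in[e,d]$ such that
\[
\Upsilon(t)\ge\Upsilon(e')+K_t(t-e')-O(q)\ge e+K_t(t-e)-O(\cE_1).
\]
So on the range $t\le T$ we can take $\Delta'=O(\cE_1)$ and $\Delta=\max_{t\le T}(\Theta(t)-I(t))_+$. Now \eqref{eq:half} gives $\Delta=O(\cE_1)$.
\end{proof}

\section{The bound for short blocks}\label{sec:short}

There may be too many short blocks to accept an error in each of them. In this section we treat many of them at once, by means of sumsets.

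We first need a measure of branching. Let $\mu$ be the distribution of $x$, or of $z$, under some law, and let $a\ge0$. For $q$-adic intervals $c,c'$ of length $q^{-a-6}$, write $c\sim c'$ if $q^{-a-6}\le\operatorname{dist}(c,c')\le q^{-a}$. For $x\in c$ define
\[
\vt_a(\mu,x)=\min\Big\{1,\ \sum_{c'\sim c}\mu(c')/\mu(c)\Big\}.
\]
By genericity, this does not change if $\mu$ is conditioned on $x_{a-2q}$.

\begin{lemma}\label{lem:w}
These weights have the following properties.
\begin{itemize}
\item[(i)] If $x$ has distribution $\mu$, then almost always, for all $a\le a'\le n$,
\[
\iota(x_{a'}\mid x_a)\le\sum_{a\le i<a'}\min\{1,q^5\vt_i(\mu,x)\}+q^3.
\]
\item[(ii)] If $\mu\ll\mu'$, then $\int\vt_a(\mu,x)\,d\mu\lessapprox\int\vt_a(\mu',x)\,d\mu$.
\item[(iii)] If $x\in c$ and $\vt_a(\mu',x)<\frac14\vt_a(\mu,x)$, then
\[
\mu'(c)\vt_a(\mu,x)\lesssim\sum_{c'=c\text{ or }c'\sim c}\big(\sqrt{\mu'(c')}-\sqrt{\mu(c')}\big)^2.
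\]
\item[(iv)] There is a measure on pairs $(x,x')$ in intervals $c\sim c'$ whose first marginal is $\vt_a(\mu,x)\,d\mu(x)$ and whose second marginal is $\lessapprox\mu$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $p_1,\dots,p_q$ be the probabilities of the next digit given $x_a$. Put $\pi_a=1-\max p_j$ and $k_a=\min(1,q^3\pi_a)$. Then $\sum p_j^{1-1/q}\le q^{k_a/q}$ up to a negligible error. This follows from concavity if $k_a=1$, and otherwise from $\sum p_j^{1-1/q}\le1+2\pi_a^{1-1/q}$. By Markov's inequality, almost always $\iota(x_{a'}\mid x_a)\le\sum_{a\le i<a'}k_i+q^2$.

Put $\kappa_i=\min(1,q^5\vt_i)$. The digits other than that of $x$ have conditional probability at least $\pi_a/2$. By genericity there is $a^*\in[a,a+q+1]$ such that a part of them, of conditional probability at least $\pi_a/4q$, lies at a distance in $(q^{-a^*-1},q^{-a^*}]$ from $x$. Hence $\kappa_i\ge k_a$ for $a^*-3\le i\le a^*$.

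Call $a$ \emph{far} if $a^*\ge a+3$. Then $x$ is within $q^{-a^*}$ of a point of $q^{-a-1}\Z\setminus q^{-a}\Z$. It follows that the intervals $[a,a^*-2]$, for far $a$, are disjoint.

Fix $\theta\in(0,1)$, and let $S=\{k_a>\theta\}$ and $S'=\{\kappa_a>\theta\}$. Each $a\in S\setminus S'$ is far. Let $i\le a^*-3$ be the first element of $S'$ after $a$. Then $i\notin S$: the row $i$ is not far, so $i\in S$ would give $i-1\in S'$. The map $a\mapsto i$ is therefore an injection of $S\setminus S'$ into $S'\setminus S$, and it moves at most one element out of any given interval. Integrating in $\theta$, we get $\sum k_i\le\sum\kappa_i+1$ on every interval.

(ii) The left side is at most $\sum_{c\sim c'}\min(\mu(c),\mu(c'))$. In each pair, $\vt_a(\mu',\cdot)=1$ on the interval with the smaller $\mu'$-mass.

(iii) Either $\mu'(c)\ge2\mu(c)$, or $\mu'(c)<2\mu(c)$ and the neighbours of $c$ have lost at least half of their mass. The inequality is immediate in both cases.

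(iv) Given $x\in c$, draw $x'$ from $\mu$ conditioned on the neighbours of $c$.
\end{proof}

Fix a final level $\bar l\le n$. With $l=\min(a+b,\bar l)$, write
\[
K(a,a'\mid b)=F(a',b,l)-F(a,b,l),\qquad M(b,b'\mid a)=F(a,b',l)-F(a,b,l).
\]
Up to $O(q)$, both decrease as the last argument increases. Let $v,b\in[30q,n-10W]$ satisfy $v+b\le\bar l$, and let $b<d\le b+W$. The \emph{defect} of the rows $[v,v+5W]$ and the columns $[b,d]$ is $D=D^x+D^z+q^2$, where
\begin{align*}
D^x&=K(v,v+5W\mid b)-K(v,v+5W\mid b+10W),\\
D^z&=M(b,d\mid v)-M(b,d\mid v+10W).
\end{align*}
Put $\Gamma(l)=F(v+5W,d,l)$ and $m_0=\lceil30/s_0\rceil$. Let $\mu_L$ be the distribution of $x$ given $(z_n,w_n)$.

The next proposition says that the height is equidistributed on a sumset. The error is linear in the defect, and it does not otherwise depend on $W$.

\begin{proposition}\label{prop:sum}
On an extension of the probability space there are sets of integers $A\subseteq[v,v+5W)$ and $B\subseteq B_0\subseteq[b,d)$, and a variable $\cR\ge|B_0\setminus B|$ with $\EE\cR\lessapprox\EE D$, such that almost always:
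\begin{itemize}
\item[(i)] $|A\cap J|\ge\sum_{a\in J}\min\{1,q^6\vt_a(\mu_L,x)\}-1$ for all intervals $J\subseteq[v,v+5W)$;
\item[(ii)] $|B_0\cap[c,c')|\ge M(c,c')-2q^3$ and $|B_0\cap[b,c')|\ge M(b,c'\mid v)-2q^3$ for $b\le c\le c'\le d$;
\item[(iii)] for $v+b\le l\le l'\le\min(\bar l,v+b+4W)$,
\[
\Gamma(l')-\Gamma(l)\ge\big|(A+B+[-m_0,m_0])\cap[l,l']\big|-\cR.
\]
\end{itemize}
\end{proposition}

\begin{proof}
In this proof $H$ and $\MI$ denote Shannon entropy and mutual information. We use the fact that the squared Hellinger distance $\|\sqrt f-\sqrt{f'}\|_2^2$ is bounded by the relative entropy, up to a factor $\log q$. Put $v^+=v+5W+10q$, $d^+=d+10q$ and $Q_0=\mathsf C(v-20q,b-20q,v+b-50q)$. At a cost $O(q)$ we consider only levels $l\le\bar l-30q$ and sums $a+c\le\bar l-20q$.

\emph{Step 1: summing mutual informations.} Fix a row $a\in[v-3q,v^+)$. Consider cells $\mathsf C(a,j,l)$ with $j\le d^+$ and $l\le\min(\bar l-10q,\,v+b+7W,\,a+j-2q)$, which determine $Q_0$, and along which $j$ and $l$ increase. By \eqref{eq:det}, each determines those whose level is lower by $2q$. Each is also determined by $x_a$ and
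\[
L^*=\mathsf C\big(v-20q,\ b+10W,\ \min(\bar l,v+b+10W-20q)\big).
\]
So the drops of $H(x_{a+1}\mid\mathsf C(a,j,l))$ over intervals of $O(q)$ levels telescope. Their sum is $\lessapprox\MI(x_{a+1};L^*\mid x_a,Q_0)$. By the chain rule, the sum of these quantities over $a$ is at most $\EE D^x+O(q)$.

The same holds for the digits of $z$, for cells in which the row and the level increase, with $D^z$ in place of $D^x$.

This also applies to noisy observations $(x_i,z_j,h\pm V)$. Here $V$ is independent and uniform on an interval of length $q^{-l}$, with $l\le i+j-4q$, and $h$ is within $q^{-l-2q}$ of $w+zx_i$. Indeed, such an observation determines $\mathsf C(i,j,l-2q)$, and it can be simulated from $\mathsf C(i,j,l+2q)$ with negligible error in total variation.

\emph{Step 2: the sets.} Given weights in $[0,1]$, start at an independent uniform point of $[0,1)$, add the weights one at a time, and select the indices at which the sum passes an integer. Each index is selected with probability equal to its weight. In any interval, the number selected is within $1$ of the sum of the weights. Define $A$ in this way from the weights in (i). Define $B_0$ from the weights $\min\{1,q^6\vt_c(\nu_0,z)\}$, where $\nu_0$ is the distribution of $z$ given $Q_0$. Then (i) holds, and (ii) follows from Lemmas \ref{lem:w}(i) and \ref{lem:sub}.

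Let $Q_{ac}=\mathsf C(a-2q,c-2q,a+c-8q)$. Let $\mu_{ac}$ and $\nu_{ac}$ be the distributions of $x$ and $z$ given $Q_{ac}$. Obtain $B$ from $B_0$ by deleting each $c$ such that $\vt_c(\nu_{ac},z)<\frac14\vt_c(\nu_0,z)$ for some row $a\in[v,v+5W)$.

The measures $\nu_{ac}$ form a martingale in $a$. For each interval of length $q^{-c-6}$, stop at the first row that causes deletion. By Lemma \ref{lem:w}(iii), convexity and optional stopping,
\[
\PP(c\in B_0\setminus B)\lessapprox\max_a\MI(z_{c+6};Q_{ac}\mid Q_0,z_{c-2q}).
\]
By Step 1, $\EE|B_0\setminus B|\lessapprox\EE D$.

\emph{Step 3: comparing different rows.} Fix a level $l$, and let $i_0=\max(v-3q,\,l+6q-d^+)$. Put $j(i_0)=d^+$, and $j(i)=\max(b,\,l-i+6q)$ for $i_0<i\le v^+$. Define
\[
h_{v^+}=w+zx_{v^+},\qquad h_i=h_{i+1}-z_{j(i)}(x_{i+1}-x_i).
\]
Then $|h_i-w-zx_i|\le q^{-l-5q}$. Let $V$ and $V'$ be independent of the flag and of each other, and uniform on $[0,q^{-l+q})$ and $[0,q^{-l-2q})$ respectively. For an interval of rows $J=[i,i']\subseteq[i_0,v^+]$ put
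\[
\cN_J=(x_{i'},\ z_{j(i)},\ h_{i'}-V).
\]
Then $\cN_J$ determines $\cN_{J'}$ whenever $J'\subseteq J$. Let $g_J$ be the square root of the conditional density of $V+V'$ given $\cN_J$. Write $\cN$ and $g$ for $J=[i_0,v^+]$, and $g_i$ for $J=\{i\}$.

The dyadic intervals, intersected with $[i_0,v^+]$, form a tree with $O(\log n)$ generations. For a child $J'$ of $J$ we have
\[
\EE\|g_J-g_{J'}\|_2^2\lessapprox\MI(V+V';\cN_J\mid\cN_{J'}).
\]
Passing to a left child forgets digits of $x$, and passing to a right child forgets digits of $z$. Expand the mutual information one digit at a time. For a given digit, generation and level there is at most one term. For a given digit and generation, the precision with which the other variable is known is non-decreasing in $l$. So Step 1 applies. By the triangle inequality along the branches of the tree,
\begin{equation}\label{eq:transport}
\sum_l\EE\max_i\|g-g_i\|_2^2\lessapprox\EE D.
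\end{equation}

\emph{Step 4: rectangles.} Let $a$ be a row and $c$ a column with $l\le a+c\le l+q$. Put $i=a-2q$ and
\[
N_{acl}=\inf\big\{\|g_i-g_i(\cdot+\tau)\|_2^2:\ q^{-a-c-12}\le|\tau|\le4q^{-a-c}\big\}.
\]
We claim that
\begin{equation}\label{eq:rect}
\EE\sum_l\sum_{a\in A,\,c\in B}N_{acl}\lessapprox\EE D.
\end{equation}
Negligible errors are omitted in this step. Put $Q=Q_{ac}$, $\xi=x_{a+8q}$, $\zeta=z_{j(i)}$, $o=h_i-V$, $r=h_i+V'$ and $r'=r+\zeta(\xi-x_i)$. Knowing $\cN_{\{i\}}$ is the same as knowing $(Q,\zeta,o)$. The number $r'-V'$ is within $q^{-l-4q}$ of $y-z_{c-2q}(x-\xi)$. Hence Step 1 bounds the sum over $a,c,l$ of
\[
\eta=\MI(\xi;\zeta,r,o\mid Q)+\MI(\zeta;\xi,r'\mid Q).
\]

Average first over the two uniform starting points of Step 2. Then apply Lemma \ref{lem:w}(ii) conditionally on $(z_n,w_n,x_i)$, from which $\cN_{\{i\}}$ can be simulated. This gives
\[
\EE\big[1_{a\in A}1_{c\in B}N_{acl}\big]\lessapprox\EE\big[\vt_a(\mu_{ac},x)\vt_c(\nu_{ac},z)N_{acl}\big].
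\]
For any two densities, $f\le2f'+2(\sqrt f-\sqrt{f'})^2$. So, at the cost of a factor $2$ and an error $\lessapprox\eta$, we may assume that $\xi$ is independent of $(\zeta,o)$ given $Q$.

Condition on $Q$. Let $f_\zeta$ be the density of $r$ given $\zeta$, and $f'_\xi$ that of $r'$ given $\xi$. Put
\[
\epsilon(\xi,\zeta)=\Big\|\sqrt{f'_\xi}-\sqrt{f_\zeta}\big(\cdot-\zeta(\xi-x_i)\big)\Big\|_2.
\]
Compare the joint distribution of $(\xi,\zeta,r')$ with the two distributions in which $\xi$, respectively $\zeta$, has been made independent. This shows that $\EE\,\epsilon(\xi,\zeta)^2\lessapprox\eta$ when $\xi$ and $\zeta$ are independent. Going round a rectangle, we obtain for $\tau=(\xi-\xi')(\zeta-\zeta')$
\[
\big\|\sqrt{f_\zeta}-\sqrt{f_\zeta}(\cdot+\tau)\big\|_2\le\epsilon(\xi,\zeta)+\epsilon(\xi',\zeta)+\epsilon(\xi',\zeta')+\epsilon(\xi,\zeta').
\]
Given $\zeta$, the pair $(o,V+V')$ has density $f_\zeta(o+t)\chi(t)$, where $\chi$ is the density of $V$. So the square of the left side bounds the mean of $\|g_i-g_i(\cdot+\tau)\|_2^2$ over $o$. Finally, choose the pairs $(\xi,\xi')$ and $(\zeta,\zeta')$ independently by Lemma \ref{lem:w}(iv). Then $\tau$ lies in the required range, and the expectation above is $\lessapprox\eta$. This proves \eqref{eq:rect}.

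\emph{Step 5: from invariance to equidistribution.} Let $E_l$ be the sum of the terms of level $l$ in \eqref{eq:transport} and \eqref{eq:rect}. Let $\iota_l$ be the information in the $l$-th digit of $V$, given $\cN$ and the earlier digits. Define $\delta_l$ by $\EE[q^{1-\iota_l}\mid\cN]=1+\delta_l$. If $p_k$ is the conditional probability that $V_l=kq^{-l}$, then expanding the variance over each group of $q$ siblings gives
\[
\delta_l\lesssim q^3\sum_k(\sqrt{p_k}-\sqrt{p_{k+1}})^2.
\]

Let $\Sigma=A+B-[6,2m_0+7]$. Suppose that $l\in\Sigma$, and that the run of $\Sigma$ containing $l$ ends at $l+j$. Then $A+B$ has bounded gaps from $l+O(1)$ up to $l+\min(j+6,q/2)$. Each of these sums supplies a translation, of the corresponding size, that moves $g$ by $O(E_l^{1/2})$ in $L^2$.

Add up $\lessapprox1$ copies of these translations. In this way every number in $[0,q^{-l}]$ can be approximated within $\theta=4q^{-l-\min(j+6,q/2)}$ by a translation that moves $g$ by $\lessapprox E_l^{1/2}$. This is where the structure of the real line is used.

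Among these translations choose $\sim q^{-l}/\theta$ under which the $3\theta$-neighbourhood of $q^{-l}\Z$ has disjoint images. This shows that the neighbourhood has $g^2$-mass $O(\theta q^l)+q^CE_l$. Now use a translation close to $q^{-l}$ to compare $p_k$ with $p_{k+1}$. We get
\[
\delta_l\le q^CE_l+O\big(q^{3-\min(j+6,q/2)}\big).
\]
The last terms add up to less than $1$ over each run, apart from a negligible amount. Each run of $\Sigma$ also contains an element outside $A+B-[6,2m_0+6]$. Therefore
\[
\sum_{l\le k\le l'}(1-\delta_k)_+\ge\big|(A+B+[-m_0,m_0])\cap[l,l']\big|-q^C\sum_kE_k-O(q).
\]

Finally, couple the different levels by taking $V=(h_{v^+}-U)\bmod q^{-l+q}$, with one uniform $U\in[0,1)$. Then $\iota_l$ is the information in the $l$-th digit of $h_{v^+}-U$, given $U$, $x_{v^+}$, $z_{d^+}$ and the earlier digits. So almost always $\sum_{l\le k\le l'}\iota_k=\Gamma(l')-\Gamma(l)+O(q)$.

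Within one residue class modulo $2q$, the products of $q^{1-\iota_k}/(1+\delta_k)$ over the levels with $\delta_k<1$ form a martingale. Also $\iota_k\ge0$ at every level. By Markov's inequality, almost always $\sum\iota_k\ge\sum(1-\delta_k)_+-O(q^2)$ on every interval. This proves (iii).
\end{proof}

To count the sumset we use the argument of Besicovitch \cite{Bes}.

\begin{lemma}\label{lem:bes}
Let $A\subseteq\Z_{\ge0}$ contain $0$, let $B\subseteq\Z$ have least element $p$, and let $e>p$ with $e\notin A+B$. Then $[p,e]$ splits into intervals $J$, each of which meets $B$, ends outside $A+B$, and satisfies
\[
|J\cap(A+B)|\ge|J\cap B|+|A\cap[1,|J|)|.
\]
\end{lemma}

\begin{proof}
Call the integers outside $A+B$ \emph{holes}. Cut after the last hole that precedes each element of $B$. In each resulting interval $J$, the elements of $B$ come before the holes. Let $b$ be the last element of $B$ in $J$, and let $d$ be the right endpoint. Send $a\in A\cap[1,|J|)$ to $b+a$ if $a\le d-b$, and to $d-a$ otherwise. This is an injection into $J\cap(A+B)\setminus B$. In the second case, $d-a$ is not in $B$ because $d$ is a hole, and it is not a hole because it precedes $b$.
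\end{proof}

We now return to statements about individual flags. Fix rows $v_1<\dots<v_Z$, at least $20W$ apart. Let $D_k$ and $\Gamma_k$ be the quantities above for $v=v_k$. Put $\kappa_a=\min\{1,q^5\vt_a(\mu_L,x)\}$. Call $u\in[v_k,v_k+W]$ an \emph{origin} for $k$ if, for all $t\le3W$,
\[
\sum_{u\le a<u+t}\kappa_a\ge(s+\lambda)t,\qquad K(u,u+t)\ge(s+\lambda)t-q^3.
\]

\begin{proposition}\label{prop:box}
Almost always the following holds. Let $[b,d]$, with $d-b\le W$, be a union of $N$ consecutive finished blocks. Let $\cZ$ be an interval of indices $k$ for which $D_k$ is defined. Then there are $p_k\in[b,d]$ and $\cR_k\ge M(b,p_k\mid v_k)+X_1$, for $k\in\cZ$, such that
\[
\sum_{k\in\cZ}\cR_k\lessapprox N+\sum_{k\in\cZ}D_k,
\]
with an exponent independent of $Z$. Moreover, suppose that $p_k<d$, that $u$ is an origin for $k$, and that $p_k\le c\le\min(b+2W,\bar l-u)$. Then $\Gamma_k(u+c)-\Gamma_k(u+p_k)+\cR_k$ is at least
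\[
\begin{cases}
M(b,d)+\rho(c-p_k)+N&\text{if }c\ge d,\\
M(b,e)+s(e-p_k)+(c-e)\ \text{ for some }e\in[p_k,c]&\text{if }c\le d.
\end{cases}
\]
\end{proposition}

\begin{proof}
Suppose that this fails, for given $b,d,\cZ$, with probability at least $q^{-q}$. Then it fails on an event $\Omega$, of probability at least $q^{-2q}$, on which $\sum D_k$ is constant to within $1$. Apply Proposition \ref{prop:sum} to $\PP'=\PP(\cdot\mid\Omega)$ and to each $v_k$. By (c), the information functions change by $O(q)$. So the errors $\cR$ have total expectation $\lessapprox\sum D_k$.

Let $\kappa'_a$ be the weights in part (i) of that proposition for $\PP'$. The relative entropy of $\PP'$ with respect to $\PP$ is $O(q)$. By Lemma \ref{lem:w}(iii) and the chain rule,
\[
\EE'\sum_a(\kappa_a-\kappa'_a)_+\lessapprox1.
\]
Choose an outcome in $\Omega$ at which both sums are at most ten times these bounds, and at which all the properties that hold almost always are satisfied. We show that the conclusion holds there, which is a contradiction.

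Call $k$ \emph{good} if $\sum_{v_k\le a<v_k+5W}(\kappa_a-\kappa'_a)_+\le1$. All but $\lessapprox1$ indices are good. Fix $k$, and let $p=p_k$ be the least element of $B$, or $d$ if $B$ is empty. Then $M(b,p\mid v_k)\le\cR+O(q^3)$. Replace $A$ by $(A-u)\cap\Z_{\ge0}$. Put $s_1=s+\lambda$, $B^+=B+\{-1,0,1\}$ and $S=A+B+[-m_0,m_0]$. We must count $S\cap[p,c]$. Let $N(e)$ be the number of blocks that end by the column $e$.

Suppose that $k$ is good. Then $|A\cap[0,t)|\ge s_1t-2$ for $t\le3W$. So $A^+=(A+[1-m_0,m_0-1])\cap\Z_{\ge0}$ contains $0$, and either it contains $[0,t)$ or it has at least $s_1t+1$ elements there. Let $e$ be the last element of $[p,c]$ outside $A^++B^+$, or $e=p$ if there is none. Lemma \ref{lem:bes} gives
\[
|S\cap[p,c]|\ge|B^+\cap[b,e]|+s_1(e-p)+(c-e)-O(1).
\]
Every block meets $B_0$. A block that is not contained in $B_0$ contains a neighbour of $B_0$ outside $B_0$. A block $J$ that is contained in $B_0$ has $|J|\ge M(J)+X_1$, and this surplus pays for one more use of Proposition \ref{prop:sum}(ii). Hence $|B^+\cap[b,e]|\ge M(b,e\wedge d)+N(e)-O(X_1+\cR)$, and
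\begin{equation}\label{eq:count}
|S\cap[p,c]|\ge M(b,e\wedge d)+s_1(e-p)+(c-e)+N(e)-O(X_1+\cR).
\end{equation}

For the other indices we prove \eqref{eq:count} with the error $q^C(N+\cR)$. By Lemma \ref{lem:w}(i) for $\PP'$ and the second property of an origin, $|A\cap[0,t)|\ge s_1t-X_1$. After a shift by $O(X_1)$ we may assume that $0\in A$, with $O(X_1)$ in place of $X_1$. In each thin block, discard all the elements of $B$ except the first. Apply Lemma \ref{lem:bes} to $A$ and $B^+$. We lose $O(X_1)$ for each block and for each interval of the splitting, so it remains to count these intervals.

Only $O(1)$ intervals have their first element of $B^+$ in a given thin block. In a dense block starting at $c'$, let $e'$ be the last hole. Since $e'-A$ misses $B^+$,
\[
|B^+\cap[c',e']|\le(1-s_1)(e'-c')+O(X_1).
\]
Compare this with \eqref{eq:dense}. The set $B^+\setminus B$ has at most $O(X_1)$ elements in $[c',e']$, plus the number of deletions in the block. This bounds the number of runs of $B^+$ there, and hence the number of intervals. The total is $O(X_1N+\cR)$, as required.

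The second assertion of the proposition follows from \eqref{eq:count} and Proposition \ref{prop:sum}(iii). For the first, note that if $e<d$, then \eqref{eq:block} and \eqref{eq:dense} give
\[
d-e\ge M(e,d)+s_1(d-e)+N-N(e)-O(X_1).\qedhere
\]
\end{proof}

\begin{remark}
The estimate gains one unit for each block. This gain will pay for the few indices that are not good.
\end{remark}

\section{The $(s,\sigma)\to s+\sigma$ bound}\label{sec:sum}

We can now prove the central estimate of the paper. Put $\gamma=(\log n)^{-1/3}$ and
\[
X_0=\exp\big(2(\log n)^{2/3}\big),\qquad\cE(m)=\exp\big(20(\log n)^{2/3}\big)\,m^\gamma.
\]

\begin{theorem}\label{thm:info}
For every law, almost always the following holds for every corner, every size $m\ge1$, and all $s,\sigma\ge s_0$ with $s+\sigma\le1$. If
\[
K(0,t)\ge st-X_0\quad\text{and}\quad M(0,t)\ge\sigma t-X_0\qquad(t\le m),
\]
then $I(m)\ge(s+\sigma)m-\cE(m)$.
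\end{theorem}

\begin{proof}
We use downward induction on $j$ to prove the statement for all laws, for $m\le2^{-j}n$, and for $s,\sigma\ge s_0-4j/q$. It is trivial if $m\le\cE(m)/2$. Otherwise fix the corner and $m$. Fix also $s$ and $\sigma$, which we may round down to multiples of $1/n$. Among the flags that satisfy Lemma \ref{lem:sub} and the induction hypothesis, suppose that the bound $I(m)\ge(s+\sigma)m-\cE(m)+2$ fails with probability at least $q^{-q}$. We derive a contradiction.

\emph{Step 1: parameters.} Let $h=q^{C_1}$, with $C_1$ to be chosen in Step 5. Put
\[
Z=qh,\qquad R=q^3Z,\qquad\Lambda=10^{1/\gamma},\qquad\e=\frac{\cE(m)}{qm},\qquad X=\frac{\e m}{2\Lambda R}.
\]
Then $\e\le2/q$ and $X\ge\exp(19(\log n)^{2/3})$. Let $s'=s-\e$ and $\sigma'=\sigma-\e$.

For $0\le i\le R$, let $a^i$ be the largest $a\le m$ with $K(0,a)-s'a\le iX$. Define $b^i$ in the same way from $M$ and $\sigma'$. All these numbers are at most $m/\Lambda$, and consecutive ones differ by at least $X/2$. By duality we may assume that $a^R\le b^R$. Put $b^*=b^R$.

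At least $R/\log_2n$ of the differences $a^{i+1}-a^i$ lie in one dyadic range $[W/2q,W/q)$. Keep every $50q$-th of the corresponding rows $a^i$. This gives $v_1<\dots<v_Z$ in $[20W,b^*-20W]$, at least $20W$ apart, with
\begin{equation}\label{eq:ladder}
K(v_k,v_k+t)\ge s't+X1_{t\ge W},\qquad M(b^*,b^*+t)\ge\sigma't,
\end{equation}
for all $t$ in range.

Condition on the failure, and on the most likely choice of the orientation, $W$, $b^*$ and all the $v_k$. This event has probability at least $q^{-H}$, where $H=O(qZ)$. From now on everything refers to the conditioned law. By (c), the information functions have changed by $O(H)$. So \eqref{eq:ladder} and the failure persist up to $O(H)$. Fix a flag for which all the earlier results, and the induction hypothesis, hold for the new law. We apply them with $s'$ in place of $s$, with $\lambda=X/20W\le1/q$, and with the final level $\bar l=m$.

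\emph{Step 2: origins.} Define
\[
\tilde K(a)=\min_{a'\le a}\Big(K(0,a')+\sum_{a'\le i<a}\kappa_i\Big).
\]
Its increments are at most $\kappa_a$. By Lemma \ref{lem:w}(i), $K(0,a)-q^3\le\tilde K(a)\le K(0,a)$. Let $u_k$ minimize $\tilde K(a)-(s'+2\lambda)a$ on $[v_k,v_k+5W]$. By \eqref{eq:ladder}, $u_k\le v_k+W$. So $u_k$ is an origin for $k$, and
\begin{equation}\label{eq:origin}
K(u_k,u_k+t)\ge\rho(t)+\lambda\min(t,W)-q^3\qquad(t\le m-u_k).
\end{equation}

Write $u=u_k$, $c^*=m-u$ and $Y(c)=G(u,c)-M_m(c)$. By \eqref{eq:marg}--\eqref{eq:restart},
\begin{equation}\label{eq:start}
\begin{split}
I(m)\ge{}&I(u)+I(u,0;b^*)+\big[Y(c^*)-Y(b^*)\big]\\
&+\big[K_u(u)-K_m(u)\big]-O(q).
\end{split}
\end{equation}
The induction hypothesis for the original law applies to the first two terms, since $H$ is much smaller than $X_0$. As $\cE(m/\Lambda)=\cE(m)/10$, their sum is at least $(s'+\sigma')(u+b^*)-\cE(m)/5-O(H)$.

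\emph{Step 3: pieces.} Divide $[b^*,m]$ into blocks. Call a block \emph{special} if it is long, or unfinished, or immediately precedes a long block. Group the other blocks, from left to right, into maximal intervals of length at most $W$, which we call \emph{groups}. A \emph{piece} is a special block or a group. Any three consecutive pieces, not including the last, have total length greater than $W$. The piece that follows a group has length at most $W$. None of this depends on $k$.

For a dense block starting at $b$, \eqref{eq:dense} and \eqref{eq:origin} allow us to use the induction hypothesis at the corner $(u,b)$. We do so for sizes up to $W_1=100X_1/\lambda$, with the slopes $s'+\lambda$ and $1-s'-\lambda$. Since $W_1\le mX^{-1/2}$, the error is at most
\[
\cE(m)X^{-\gamma/2}=2q\Lambda RX^{1-\gamma/2}\le X/q.
\]
So Proposition \ref{prop:dense} applies with $\cE_1=X/q$.

\emph{Step 4: the bound given by one origin.} Let $k$ belong to an interval $\cZ$ of indices, to be chosen below. For each group $[b,d]$, apply Proposition \ref{prop:box} to the indices in $\cZ$ with $v_k+b\le m$. Let $P_1,\dots,P_r$ be the pieces that start before $c^*$. We choose columns $c_i\in P_i$, from right to left.

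For the last piece $P_r=[b,d]$, let $c_r=b$ if it is a dense block, $c_r=c^*$ if it is a thin block, and $c_r=\min(p_k,c^*)$ if it is a group. For some $e\in[c_r,c^*]$ we have
\[
Y(c^*)-Y(c_r)\ge M(b,e)+s'(e-c_r)+(c^*-e)-O(\cE_1+\cR_k),
\]
where $\cR_k$ is present only for a group. This follows from Proposition \ref{prop:dense} for a dense block, and is trivial for a thin one. For a group it follows from Proposition \ref{prop:box}, because by submodularity the increments of $Y$ dominate those of $\Gamma_k(u+\cdot)$.

Now let $i<r$, $P_i=[b,d]$ and $c=c_{i+1}$. We claim that $c_i$ can be chosen so that
\begin{equation}\label{eq:piece}
Y(c)-Y(c_i)\ge M(b,d)+\rho(c-c_i)-O(\cE_1)+T_i.
\end{equation}
Here $T_i=0$ for a special block. For a group of $N$ blocks,
\[
T_i=N+\big[M(b,d\mid v_k+10W)-M_m(b,d)\big]-O(\cR_k).
\]

For a dense special block, take $c_i=b$ and use Proposition \ref{prop:dense} and \eqref{eq:restart}. For a thin one, let $c_i$ be given by Lemma \ref{lem:kau} at the corner $(u,b)$, and use \eqref{eq:origin}. Do the same for a group with $p_k=d$. In that case $M(b,d)$, $N$ and the bracket are all $O(\cR_k)$.

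For a group with $p=p_k<d$, take $c_i=p$. Submodularity gives, up to $O(q)$,
\begin{gather*}
Y(c)-Y(p)\ge\Gamma_k(u+c)-\Gamma_k(u+p)+M(p,d\mid u)-M_m(p,d),\\
M(p,d\mid u)\ge M(b,d\mid v_k+10W)-M(b,p\mid v_k).
\end{gather*}
So \eqref{eq:piece} follows from Proposition \ref{prop:box}.

We add these inequalities. Since $c_{i+4}-c_i>W$, the terms $\lambda\min(c_{i+1}-c_i,W)$ contribute at least $Xr/100-O(X)$. This absorbs any error $O(\cE_1)$ for each piece. By \eqref{eq:ladder}, $M(b^*,e)\ge\sigma'(e-b^*)-O(H)$, and also $c_1-b^*=O(X_0+\cR_k)$.

Let $N_k$ be the number of blocks in the groups among $P_1,\dots,P_{r-1}$, and write $r_k=r$. From now on $\cR_k$, $D_k$, $D^x_k$ and $D^z_k$ denote sums over all groups $[b,d]$ with $v_k+b\le m$.

Two terms have not been used yet. The brackets in $T_i$ telescope over the later indices, so their sum is at least $\sum_{k'>k}D^z_{k'}-O(qZr_k)$. Next, since $u\le b^*$, the last bracket in \eqref{eq:start} is at least
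\[
\sum_{k'<k}\big[K(v_{k'},v_{k'}+5W\mid b^*)-K_m(v_{k'},v_{k'}+5W)\big]-O(qZ).
\]
The intervals $[b,b+10W]$ attached to the groups have bounded overlap. So the term of index $k'$ is at least $D^x_{k'}/C-O(qr_{k'})$. Let $k_0\le k$ be any index with $r_{k_0}\le2r_k$. Discarding the terms with $k'<k_0$, we obtain
\begin{equation}\label{eq:one}
\begin{split}
I(m)\ge{}&(s'+\sigma')m-\tfrac15\cE(m)-O(X)+\frac{Xr_k}{200}+N_k-C\cR_k\\
&+\frac1C\sum_{k_0\le k'<k}D^x_{k'}+\sum_{k'>k}D^z_{k'}.
\end{split}
\end{equation}

\emph{Step 5: choosing the origin.} Both $N_k$ and $r_k$ are non-increasing in $k$. So there is an interval of at least $Z/(3\log_2n)$ indices on which $N_k+1$ and $r_k$ vary by a factor at most $2$. Let $k_0$ be its first index. Inside it, and avoiding $k_0$, choose nested intervals $\cZ_0\supset\cZ_1\supset\cdots$. Each is obtained from the previous one by removing $h$ indices at both ends, and there is room for more than $4\log_2n$ of them.

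Put $S_i=1+\sum_{k\in\cZ_i}D_k$. Since $1\le S_i\le n^3$, some $i$ has $S_i\le2S_{i+1}$. Then one of the sums of $D^x_k$ and of $D^z_k$ over $\cZ_{i+1}$ is at least $S_i/4-O(q^2Zr_{k_0})$. Let $\cZ$ be the right end of $\cZ_i\setminus\cZ_{i+1}$ in the first case, and its left end in the second. For every $k\in\cZ$, the second line of \eqref{eq:one} is then at least $S_i/C-O(q^2Zr_k)$.

All the groups used by the indices in $\cZ$ are counted in $N_{k_0}$. So Proposition \ref{prop:box} gives $\sum_{k\in\cZ}\cR_k\le q^C(N_{k_0}+S_i)$, with $C$ independent of $h$. If $C_1$ is large, some $k\in\cZ$ therefore has
\[
C\cR_k\le N_k+1+S_i/C.
\]
For this $k$, \eqref{eq:one} gives
\[
I(m)\ge(s+\sigma)m-2\e m-\tfrac15\cE(m)-O(X)\ge(s+\sigma)m-\tfrac12\cE(m).
\]
This contradicts the failure. Each of the $O(\log n)$ stages of the induction adds a negligible set of exceptions, and the proof is complete.
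\end{proof}

\section{$F^+_\alpha$-sets}\label{sec:F}

It remains to pass from Theorem \ref{thm:info} to Furstenberg sets. There we have no hypothesis on $M$, and we obtain one by moving the corner.

\begin{proof}[Proof of Theorem \ref{thm:disc}]
Take $q\sim(\log\log\frac1\delta)^3$ and $n=\lfloor\log_q\frac1\delta\rfloor$. By approximation we may assume that each $\nu_\ell$ has finite support, at the cost of a constant factor in $A$. Choose $\ell\in\mathcal L$ uniformly, and then choose a point according to $\nu_\ell$.

Rescale so that $x,z<\frac12$. Then apply the map
\[
(x,z,w)\mapsto(x+r,\ z+r',\ w-zr+r''),
\]
with $r,r',r''$ independent and uniform on $[0,\frac12)$. It is induced by an affine map of the plane with bounded distortion. For some choice of these numbers, all but a negligible proportion of the flags are generic. Conditioning on the generic ones, we get a law for which, almost always,
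\[
K(0,t)\ge\alpha t-X_0,\qquad G(0,t)\ge\beta t-X_0\qquad(t\le n).
\]
If $N$ squares of side $\delta$ cover $E$, then also $F(n,0,n)\le\log_qN+O(q)$ almost always.

Put $\sigma=(\beta-\alpha)/2$, so that $\alpha+\sigma=\beta-\sigma\le1$. Fix a flag for which these bounds, Lemma \ref{lem:sub} and Theorem \ref{thm:info} hold. Let $b$ minimize $M(0,b)-\sigma b$ on $[0,n]$. Then $M(0,b)\le\sigma b$, and the hypotheses of Theorem \ref{thm:info} hold at the corner $(0,b)$. By \eqref{eq:marg} and \eqref{eq:restart},
\begin{align*}
F(n,0,n)&\ge K(0,n)+G(0,b)-M(0,b)+I(0,b;n-b)-O(q)\\
&\ge\alpha n+(\beta-\sigma)b+(\alpha+\sigma)(n-b)-2\cE(n)\\
&=\tfrac{3\alpha+\beta}2\,n-2\cE(n).
\end{align*}
Finally, $\cE(n)=\exp(21(\log n)^{2/3})$, so $q^{O(\cE(n))}\le\Phi(\delta)$ for small $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
After a translation, there are $c>0$ and a set $\Omega\subseteq[0,1]$ of outer measure at least $c$ with the following property. For each $z\in\Omega$, some line $\ell_z$ of slope $z$ meets $E\cap([0,1]\times\R)$ in a set of $\alpha$-dimensional Hausdorff content at least $c$.

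Cover this part of $E$ by small closed dyadic squares contained in $[0,1]\times\R$. Suppose that $N_k$ of them have side $2^{-k}$, and let $E_k$ be their union. We may assume that each $N_k$ is finite. Since $\sum k^{-2}<\infty$, for each $z\in\Omega$ there is $k$ such that $E_k\cap\ell_z$ has content $\gtrsim ck^{-2}$. For the same reason, one value of $k$ serves for a set of slopes of outer measure $\gtrsim ck^{-2}$.

Put $\delta=2^{-k}$, and let $\mathcal L$ consist of the lines $\ell_z$ for a maximal $\delta$-separated subset of these slopes. Frostman's lemma provides the measures $\nu_\ell$ on $E_k\cap\ell$. The hypotheses of Theorem \ref{thm:disc} then hold with $\beta=1$ and $A\lesssim k^2/c$. If the squares are small enough, we conclude that $N_kh(2^{-k})\ge1$. Since $h$ is doubling, $\HH h(E)>0$.
\end{proof}

\begin{remark}
Proposition \ref{prop:sum} and the two lemmas of Section \ref{sec:long} lose only powers of $q$, that is, powers of $\log\log\frac1\delta$ in the exponent. The larger gap $\Phi$ comes from the recursion in Theorem \ref{thm:info}, through the two initial terms of \eqref{eq:start} and the initial parts of the dense blocks.
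\end{remark}

\end{document}
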